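\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{theor}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\NC}{NC}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\inn}{int}

\begin{document}

\title{Secret sharing and the Wiener property of discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A group has the Wiener property if every proper closed two-sided ideal of its $L^1$-algebra is annihilated by a unitary representation. This form of Wiener's Tauberian theorem is known to fail for some Lie groups and some totally disconnected groups, none of them discrete. We show that it fails for non-abelian free groups, and more generally for all large groups. The ideal is shared between two finite groups, and each of them alone sees only the kernel of a unitary representation. We also exhibit a non-amenable group that has the Wiener property.
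\end{abstract}

\section{Introduction}

A locally compact group $G$ has the {\em Wiener property} if every proper closed ideal of $L^1(G)$ is annihilated by a non-zero unitary representation of $G$. Ideals are always two-sided. For abelian groups this is Wiener's Tauberian theorem. For discrete $G$ it says that every non-zero weak$^*$-closed subspace of $\ell^\infty(G)$ that is invariant under left and right translations contains a non-zero positive definite function.

The property was studied by Leptin \cite{Le76}; see \cite{Pa01} for a survey. It fails for non-compact semisimple Lie groups and for some solvable ones \cite{Le76,LP79}. Recently Carter and White \cite{CW26} disproved it for many groups with a Gelfand pair, by finding a maximal closed ideal that is not self-adjoint. These groups are not discrete. On the positive side, a discrete group has the Wiener property if $\ell^1(G)$ is hermitian, but by Omland's theorem \cite{Om26} this covers only the FC-hypercentral groups.

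Does every discrete group have the Wiener property? As far as we know, this has remained open even for free groups. The difficulty is that $\ell^1(G)$ has a unit. A compact perturbation of a unitary representation is of no use, since it becomes unitary again in the Calkin algebra. Our main result gives a negative answer.

\begin{theor}\label{thm: pair}
There is a finite two-generated group $K$ such that $\ell^1(K*K)$ has a proper closed ideal $\mathcal I$ with $\mathcal I+\mathcal I^*=\ell^1(K*K)$. In particular, $K*K$ does not have the Wiener property, and no maximal ideal containing $\mathcal I$ is self-adjoint.
\end{theor}

A group is {\em large} if it has a subgroup of finite index that maps onto a non-abelian free group. Non-abelian free groups, $\SL_2(\Z)$ and hyperbolic surface groups are large. The failure extends to all these groups, but not to all non-amenable ones.

\begin{theor}\label{thm: main}
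\begin{enumerate}
\item No large discrete group has the Wiener property.
\item The non-amenable discrete group $\SL_\infty(\Q)=\bigcup_m\SL_m(\Q)$ has the Wiener property.
\end{enumerate}
\end{theor}

\begin{proof}
Part 2 is proved in Section \ref{sec: wiener}. We deduce part 1 from Theorem \ref{thm: pair}. A large group $G$ has a normal subgroup $N$ of finite index that maps onto a free group of rank at least $4$, and hence onto $K*K$. The preimage of $\mathcal I$ in $\ell^1(N)$ is a proper closed ideal that no non-zero unitary representation annihilates. So it is dense in $C^*(N)$. It has finitely many $G$-conjugates. Their intersection $\mathcal I_0$ contains their product, and is therefore dense as well. If $T$ is a transversal for $N$, then $\bigoplus_{t\in T}\mathcal I_0t$ is a proper closed ideal of $\ell^1(G)$ that contains $\mathcal I_0$. No non-zero unitary representation annihilates it.
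\end{proof}

The construction resembles Alpeev's secret sharing for random walks \cite{A24}, which generalizes an example of Kaimanovich \cite{Ka24}. There two measures with trivial Poisson boundary are coupled through a key that neither marginal reveals, and the coupling has a non-trivial boundary. Here two unitarizable representations of $K$ are coupled through one common idempotent, and the coupling is not unitarizable. In Section \ref{sec: wiener} we use an analogue of a device of \cite{A24}, a F\o lner average whose terms carry labels.

In \cite{A24} long products are decoded uniquely from the top scale down, using the switching elements of \cite{FHTF19,ErKa23}. We also work from the top scale down, but we must treat every word, and uniqueness fails. The main new step is Lemma \ref{lem: criterion}, which bounds the total contribution of all decodings independently of the length of the word. The bookkeeping uses Speicher's free cumulants \cite{NS06,Sp98}.

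\section{Criterion for boundedness of a class function}\label{sec: criterion}

Throughout, $C$ is an absolute constant that may change from line to line.

Let $G=K_1*K_2$, where $K_1,K_2$ are finite groups of {\em odd} order. A {\em letter of colour $j$} is a non-trivial element of $K_j$. A word is reduced if its colours alternate. The {\em defect} $d(k_1,\dots,k_r)$ of a sequence of letters is defined as follows. If both colours occur, it is the number of colour changes in the cyclic order. If only one occurs, it is $0$ when $k_1\cdots k_r=e$, and $1$ otherwise.

Let $\tau:G\to\C$ be constant on conjugacy classes, with $\tau(e)=1$. Write $\NC(r)$ for the lattice of non-crossing partitions of $\{1,\dots,r\}$; it has at most $4^r$ elements. For a word $w=k_1\cdots k_r$ and a set $V$ of positions, $w_V$ is the product of the letters in $V$, in increasing order. The {\em free cumulants} $\kappa$ of $\tau$ are determined by
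\begin{equation}\label{eq: moment}
\sum_{\pi\le\sigma}\kappa_\pi=\tau_\sigma\quad(\sigma\in\NC(r)),\qquad
\kappa_\pi=\prod_{V\in\pi}\kappa((k_i)_{i\in V}),\quad
\tau_\sigma=\prod_{V\in\sigma}\tau(w_V).
\end{equation}
By M\"obius inversion, $\kappa(k_1,\dots,k_r)$ is a linear combination of the $\tau_\sigma$ with coefficients of modulus at most $4^r$. See \cite[Lectures 9--11]{NS06}.

Let $\|g\|$ be the least number of conjugates of letters whose product is $g$, and put $\omega(g)=(1+\|g\|)^{-2}$. Then $\omega$ is conjugation invariant and $\omega(g)\omega(h)\le\omega(gh)$.

\begin{lem}\label{lem: criterion}
There is an absolute constant $\delta\in(0,1)$ with the following property. For every $R\ge1$ there is $\varepsilon\in(0,1)$, depending only on $R$, such that if
\begin{equation}\label{eq: hyp}
|\kappa(k_1,\dots,k_r)|\le R^r\varepsilon^{d(k_1,\dots,k_r)}
\end{equation}
for all sequences of letters, then $|\tau(g)|\le\delta\,\omega(g)$ for all $g\ne e$.
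\end{lem}

The proof takes the rest of this section. We begin with periodic words, which are the reason for requiring odd order. The function $h$ below is a counting quasimorphism, as in \cite{EF97}.

\begin{lem}\label{lem: periodic}
If $u$ is a non-empty reduced word of even length, then for all $x,y\in G$
\[\sum_{n\in\Z}\omega(xu^n)\,\omega(u^{-n}y)\le C\,\omega(xy).\]
\end{lem}

\begin{proof}
Occurrences of $u$ and $u^{-1}$ in a reduced word cannot overlap. Otherwise their union would be a reduced word equal to its inverse, with an involution or two cancelling letters in the middle. Hence $u^{-1}$ does not occur in $u^n$ for $n>0$.

Let $c(g)$ be the largest number of disjoint occurrences of $u$ in the reduced word of $g$, and let $h(g)=c(g)-c(g^{-1})$. Then $h(u^n)=n$. If $akb$ is reduced, where $k$ is a letter or is empty, then $c(akb)-c(a)-c(b)\in\{0,1\}$, so $|h(akb)-h(a)-h(b)|\le1$. Any $g,g',gg'$ have reduced forms $akb$, $b^{-1}k'a'$, $ak''a'$ of this kind. Thus $|h(gg')-h(g)-h(g')|\le3$. Also $|h|\le1$ on conjugates of letters. It follows that $|h(g)|\le4\|g\|$, and so $\|u^n\|\ge|n|/4$.

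By the triangle inequality, at most $8m+1$ integers $n$ satisfy $\|xu^n\|\le m$. So $\sum_n\omega(xu^n)\le C$, and likewise $\sum_n\omega(u^{-n}y)\le C$. For each $n$, one of $\|xu^n\|$ and $\|u^{-n}y\|$ is at least $\|xy\|/2$, and the corresponding factor is at most $4\omega(xy)$.
\end{proof}

We prove Lemma \ref{lem: criterion} by induction on the length of $g$. For letters it holds if $R\varepsilon\le\delta/4$. By conjugation invariance it remains to treat a cyclically reduced word $w=k_1\cdots k_\ell$ with $\ell\ge2$, assuming the estimate for shorter elements. We fix such a word.

Call a set $V$ of positions {\em trivial} if $w_V=e$. A set with a non-crossing partition into trivial blocks is trivial, as one sees by removing innermost blocks one at a time.

For a function $f$ on $\NC(\ell)$ put $\langle f\rangle=\sum_\pi f(\pi)\kappa_\pi$, so that $\tau(w)=\langle1\rangle$. For an interval $A$ let $\theta_A(\pi)$ be $1$ if $A$ is a union of blocks of $\pi$, and $0$ otherwise. A family of intervals {\em generates} the partition $\sigma\in\NC(\ell)$ in which two positions share a block if they belong to the same members of the family. The product of the corresponding $\theta_A$ is the indicator $1_{\le\sigma}$, and $\langle1_{\le\sigma}\rangle=\tau_\sigma$ by \eqref{eq: moment}. Put
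\[\Omega(\sigma)=\prod_{V\in\sigma}\omega(w_V).\]
Since $\omega(y)\omega(xz)\le\omega(xyz)$, adding an interval to the family does not increase $\Omega$.

A {\em strip} is a pair $s=(I,J)$ of non-empty intervals such that $I$ lies to the left of $J$ and $w_Iw_J=e$. We identify it with $I\cup J$. The two sides have the same length and mirror each other letter by letter. A subinterval of $I$ together with its mirror image is a {\em substrip}. Let $\hull(s)$ be the smallest interval containing $s$, and let $\inn(s)$ be the interval between $I$ and $J$. Since $w$ is cyclically reduced,
\begin{equation}\label{eq: two}
\inn(s)\text{ and the complement of }\hull(s)\text{ are non-empty and non-trivial.}
\end{equation}
Define
\[M_s=M_{I,J}=\theta_{\hull(s)}\,\theta_{\inn(s)}\,(1-\theta_I).\]
If $M_s(\pi)=1$, then $I\cup J$ is a union of blocks of $\pi$, and one of them meets both $I$ and $J$. A family of strips is {\em compatible} if the product of its functions $M_s$ is not identically zero.

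We now decompose the function $1$ by a branching procedure. Initially all positions are {\em alive}. There is a stage for each power of two $L\le\ell$, in decreasing order. The {\em $L$-cells} are the non-empty sets $(iL,(i+1)L]\cap\{1,\dots,\ell\}$. At stage $L$ we visit the $L$-cells from left to right. We skip a cell $I$ unless it has length $L$ and is entirely alive. Otherwise its {\em candidates} are the entirely alive intervals $J$ for which $(I,J)$ is a strip, and we make one of the following choices:
\begin{enumerate}
\item {\em accept} a strip $(I,J)$, where $J$ is a candidate; this kills $I\cup J$ and contributes the factor $M_{I,J}$;
\item {\em reject} $I$; this contributes the factor $1-\sum_JM_{I,J}$, with the sum over all candidates.
\end{enumerate}
Let $Lx_L$ be the number of alive positions at the start of stage $L$. If at least $x_L/8$ strips are accepted during stage $L$, the procedure is {\em interrupted} at the end of that stage. If this never happens, it is {\em complete} after stage $1$.

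A {\em history} $H$ is a full sequence of choices, and $f_H$ is the product of its factors. A history is determined by its accepted strips. The factors available at each choice sum to $1$, so
\begin{equation}\label{eq: histories}
\tau(w)=\sum_H\langle f_H\rangle .
\end{equation}
We discard the histories whose accepted strips are incompatible, since for them $f_H=0$.

Call an $L$-cell {\em active} if stage $L$ takes place and the cell contains an alive position at its start. At the first stage $x_L\ge1$. If the procedure goes on after stage $L$, then $x_{L/2}\ge\frac32x_L$. So fewer than $x_L/4$ strips are accepted before stage $L$, and at that point the alive set consists of at most $1+x_L/2$ intervals. Hence at most $x_L+2(1+x_L/2)\le4x_L$ of the $L$-cells are active, and
\begin{equation}\label{eq: active}
\text{stage $L$ and the earlier stages have at most $12x_L$ active cells in total.}
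\end{equation}
The {\em size} of $H$ is $X=\lceil x_L\rceil$, where $L$ is its last stage.

An {\em extension} of $H$ is a compatible family $\F$ that consists of all accepted strips and, for each rejected cell $I$, at most one strip $(I,J)$ with $J$ a candidate. Let $\sigma_\F$ be the partition generated by the hulls of its members.

\begin{lem}\label{lem: counting}
For every $X\ge1$,
\[\sum_{H\text{ of size }X}\ \sum_{\F\text{ extension of }H}\Omega(\sigma_\F)\le C^X\omega(w).\]
\end{lem}

\begin{proof}
We fix several pieces of data, each with at most $C^X$ possible values, and then sum over the exact positions of the strips.

First fix the active cells. They are described by saying which halves of each active cell are active, so by \eqref{eq: active} there are at most $C^X$ possibilities. Also fix which of them are left sides of strips in $\F$, and which of those strips are accepted.

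Next we locate the right sides approximately. For each $\F$ choose $\pi$ with $M_s(\pi)=1$ for all $s\in\F$. For $(I,J)\in\F$ with $|I|=L$, choose a block $V_I\subset I\cup J$ of $\pi$ that meets both sides. Let $i_I=\max(V_I\cap I)$ and $j_I=\min(V_I\cap J)$. Let $I^*$ be the $L$-cell containing $j_I$; it is active and lies to the right of $I$. The arcs $(i_I,j_I)$ join consecutive elements of blocks, so they do not cross. Hence, for fixed $L$, the arcs $(I,I^*)$ do not cross. Like a system of brackets, they are determined by the number of arcs starting and ending at each active cell. So there are at most $C^X$ possible maps $I\mapsto I^*$, and we fix one.

This map is at most $3$-to-$1$. Indeed, consider the strips with a given $I^*$, and omit the one whose left side is adjacent to $I^*$, if there is one. The remaining left sides are disjoint from all the right sides. For two distinct remaining strips $(I,J)$ and $(I',J')$ we have $j_I\notin J'$, since otherwise $V_I\subset I'\cup J'$, whereas $V_I$ meets $I$. If three strips remained, the right side of one would lie strictly between two points of $I^*$. This is impossible, as it has length $L$.

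Write $\hull(I,J)=(a_I,b_I]$. The point $a_I$ is now fixed. The point $b_I$ lies in a fixed {\em window}, the union of $I^*$ and the next $L$-cell. Each position is in at most six windows of a given stage. Order the strips as their cells are visited, and let $m_I$ be the number of points $a_{I'},b_{I'}$ of earlier strips that lie in the window of $I$. By \eqref{eq: active},
\[\sum_Im_I\le\sum_L6\cdot24x_L\le CX.\]
So we may fix all the numbers $m_I$ too.

It remains to sum over the $b_I$, from the last to the first. Suppose that the strips before $I$ are given, and let $\sigma$ be generated by their hulls. Let $\sigma_b$ be obtained by adding the interval $(a_I,b]$. We claim that
\begin{equation}\label{eq: step}
\sum_b\Omega(\sigma_b)\le C(1+m_I)\,\Omega(\sigma),
\end{equation}
where $b$ runs over the points of the window at which a strip with left side $I$ ends.

Divide these points into at most $4(1+m_I)$ groups, each of diameter at most $L/2$ and with no earlier point $a_{I'}$ or $b_{I'}$ strictly between two of its members. A group with one member contributes at most $\Omega(\sigma)$. Take a larger group, with least member $b_0$. An occurrence of $w_I^{-1}$ ends at each of its members $b$. So each non-zero difference $b-b_0$ is a period of this word, and is at most $L/2$. By the Fine--Wilf theorem \cite{FW65}, a word with periods $p,q$ and length at least $p+q$ has period $\gcd(p,q)$. Hence $b-b_0=np$, where $p$ is the least period of $w_I^{-1}$, and $w_{(b_0,b]}=u^n$, where $u$ is its suffix of length $p$. The number $p$ is even, since colours alternate.

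All the intervals $(b_0,b]$ lie in one block $V$ of $\sigma$. Write $w_V=xyz$, where $y=w_{V\cap(a_I,b_0]}$. In $\sigma_b$ this block contributes $\omega(yu^n)\omega(u^{-n}zx)$. By Lemma \ref{lem: periodic}, the sum over $n$ is at most $C\omega(w_V)$. The contributions of the other blocks do not increase. This proves \eqref{eq: step}.

Iterating \eqref{eq: step} gives the bound $\omega(w)\prod_IC(1+m_I)\le C^X\omega(w)$.
\end{proof}

\begin{lem}\label{lem: interrupted}
If $H$ is an interrupted history of size $X$, then
\[|\langle f_H\rangle|\le C^X\delta^{1+X/128}\sum_{\F\text{ extension of }H}\Omega(\sigma_\F).\]
\end{lem}

\begin{proof}
Let $L$ be the last stage. Call the strips accepted at this stage {\em new}, and let $q\ge X/16$ be their number. We will show that, after cancellation, every term in the expansion of $f_H$ has at least $q/4$ non-trivial blocks.

The accepted strips are disjoint and compatible. So for any two of them, either the hulls are disjoint or one strip lies between the sides of the other. This makes them a forest under nesting. For an accepted strip $s$, let $Q_s$ be $\inn(s)$ with the hulls of the children of $s$ removed. All positions in $Q_s$ are alive. Let $N$ be the number of $s$ for which $Q_s$ is non-trivial.

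Link $s$ to $s'$ if $s'$ is its only child and $Q_s$ is trivial (possibly empty). This divides the accepted strips into chains. If $s$ precedes $s''$ in a chain, then $\hull(s)\setminus\inn(s'')$ is a strip, and the members of the chain from $s$ to $s''$ are substrips of it. The last member $s$ of a chain has non-trivial $Q_s$ or at least two children. A forest has fewer branching vertices than leaves, and leaves have non-trivial $Q_s$ by \eqref{eq: two}. So there are at most $2N$ chains.

In each chain, group the new strips into consecutive triples, leaving out at most two. A triple $s,s',s''$ gives a strip $S=\hull(s)\setminus\inn(s'')$. We get strips $S_1,\dots,S_h$ that are disjoint from each other and from the non-trivial sets $Q_s$. Since $3h\ge q-4N$,
\begin{equation}\label{eq: many}
N+h\ge q/4 .
\end{equation}

Let $I_i$ be the $2L$-cell containing the left side of the middle strip of the $i$-th triple. It lies in the left side of $S_i$. Let $J_i$ be its mirror image in $S_i$. Both were entirely alive at the start of stage $L$. Otherwise $I_i$ would meet the left side of an older strip of the chain. That side is a cell of length at least $2L$, so it would contain $I_i$ and overlap the middle strip. Thus $I_i$ was rejected at stage $2L$, and $J_i$ was one of its candidates.

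Write the factor of $I_i$ as $(1-M_{I_i,J_i})-\sum_{J\ne J_i}M_{I_i,J}$. Multiply out $f_H$, keeping the first brackets intact:
\[f_H=\sum_\F\pm\prod_{s\in\F}M_s\prod_{i:\ I_i\text{ is not a left side in }\F}(1-M_{I_i,J_i}).\]
Incompatible families contribute zero, so we take the sum over the extensions of $H$ that contain no $(I_i,J_i)$. Now expand in the functions $\theta$. For $s=(I_i,J_i)$ this uses
\begin{equation}\label{eq: three}
1-M_s=1-\theta_{\hull(s)}\theta_{\inn(s)}+\theta_{\hull(s)}\theta_{\inn(s)}\theta_{I_i}.
\end{equation}
Each $\F$ gives at most $3^{12X}$ terms $\pm1_{\le\sigma}$, with $\Omega(\sigma)\le\Omega(\sigma_\F)$. In every term the generating intervals include $\hull(s)$ and $\inn(s)$ for all accepted $s$. In particular, each $S_i$ and each $Q_s$ is a union of blocks of $\sigma$.

We claim that the terms in which some $S_i$ contains only trivial blocks cancel after applying $\langle\cdot\rangle$. Take such a term and the least such $i$. The blocks in $S_i$ are substrips. Indeed, one of them consists of consecutive elements of $S_i$. It is trivial and both sides of $S_i$ are reduced, so it is an innermost substrip. Remove it and repeat.

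Consequently $I_i$ is not a union of blocks, and for a candidate $J$ the set $I_i\cup J$ can be a union of blocks only if $J=J_i$. So the term uses one of the first two summands of \eqref{eq: three}. Exchange these summands. This changes the sign. It does not change the blocks outside $S_i$, since each of them lies in $\inn(S_i)$ or outside $\hull(S_i)$. Inside $S_i$ it either cuts substrips into substrips or merges trivial blocks, so all blocks there stay trivial. We have an involution that reverses the sign and preserves $\tau_\sigma$, which proves the claim.

In each remaining term, $\sigma$ has at least $\max(2,q/4)\ge1+X/128$ non-trivial blocks, by \eqref{eq: two} and \eqref{eq: many}. All blocks have fewer than $\ell$ elements. The induction hypothesis gives $|\tau_\sigma|\le\delta^{1+X/128}\Omega(\sigma)$.
\end{proof}

\begin{lem}\label{lem: complete}
If $H$ is a complete history of size $X$, then
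\[|\langle f_H\rangle|\le(CR)^X\varepsilon^{X/8}\sum_{\F\text{ extension of }H}\Omega(\sigma_\F).\]
\end{lem}

\begin{proof}
Let $Y$ be the set of positions alive at the end, so $\frac34X\le|Y|\le X$. Suppose that $\pi$ has a trivial block $\{i,j\}\subset Y$ with $i<j$. The cell $\{i\}$ was rejected, and $\{j\}$ is its only candidate $J$ with $M_{\{i\},J}(\pi)=1$. Hence $f_H(\pi)=0$. Also, $f_H(\pi)=0$ unless $Y$ is a union of blocks. Therefore
\[\langle f_H\rangle=\sum_\lambda\langle f_H\cdot1_{\{\pi|_Y=\lambda\}}\rangle,\]
where $\lambda$ runs over the non-crossing partitions of $Y$ with no trivial block of size two. There are at most $4^X$ of them.

Multiply out $f_H$ and drop the incompatible families. Each extension $\F$ gives at most $2^{12X}$ terms $\pm1_{\le\sigma}$, in which $Y$ is a union of blocks of $\sigma$. The number $\langle1_{\le\sigma}\cdot1_{\{\pi|_Y=\lambda\}}\rangle$ is zero unless $\lambda$ refines $\sigma|_Y$. In that case it equals
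\[\kappa_\lambda\prod_{V\in\sigma,\ V\cap Y=\varnothing}\tau(w_V).\]
By the induction hypothesis and the inequality $\omega(w_V)\ge4^{-|V|}$, its modulus is at most $|\kappa_\lambda|\,4^X\Omega(\sigma_\F)$.

Let $d(V)$ be the defect of the letters in $V$, and let $d(\lambda)=\sum_{V\in\lambda}d(V)$. In view of \eqref{eq: hyp}, it is enough to show that $|Y|\le6d(\lambda)$ when $\lambda$ refines $\sigma|_Y$.

The blocks of $\lambda$ and the accepted strips form a non-crossing partition. Consider its nesting forest. A leaf is an interval, so it belongs to $\lambda$ and has positive defect. Hence there are at most $d(\lambda)$ leaves. A block $V$ made of $r(V)$ maximal intervals has at least $r(V)-1$ children, so $\sum_V(r(V)-2)^+\le d(\lambda)$. Adjacent letters of $w$ have different colours, so $|V|\le r(V)+d(V)$. If $V\in\lambda$ has defect zero, it is trivial and of one colour, and then $|V|=r(V)\ge3$. Thus every $V\in\lambda$ satisfies
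\[|V|\le3(r(V)-2)^++3d(V).\]
Summing over $V$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: criterion}]
By \eqref{eq: histories} and Lemmata \ref{lem: counting}, \ref{lem: interrupted} and \ref{lem: complete},
\[|\tau(w)|\le\omega(w)\Big(\delta\sum_{X\ge1}(C\delta^{1/128})^X+\sum_{X\ge1}(CR\varepsilon^{1/8})^X\Big).\]
Choose $\delta$ so that the first series is at most $1/2$. Then choose $\varepsilon\le\delta/(4R)$ so that the second is at most $\delta/2$. These choices do not depend on $w$, $K_1$ or $K_2$, so the induction closes.
\end{proof}

\section{Cumulants of the amalgamated free product}\label{sec: amalgam}

Let $n\ge2$, and let $P\in M_n(\C)$ be an orthogonal projection of rank one. Give $D=\C P\oplus\C(1-P)$ the supremum norm. Put $\varphi(a)=\Tr(Pa)$. The trace-preserving conditional expectation onto $D$ is
\begin{equation}\label{eq: expectation}
E(a)=\varphi(a)P+\frac{\Tr(a)-\varphi(a)}{n-1}(1-P).
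\end{equation}

We use the following standard facts \cite{VDN92,Sp98}. The amalgamated free product $\mathcal A=M_n(\C)*_DM_n(\C)$ has a conditional expectation $E$ onto $D$ that extends \eqref{eq: expectation} on both factors, and $\tau=\frac1n\Tr\circ E$ is a trace on $\mathcal A$. The $D$-valued cumulants $\kappa^D$ satisfy $E(a_1\cdots a_r)=\sum_{\pi\in\NC(r)}\kappa^D_\pi$, and are recovered from nested moments by the same M\"obius inversion as before. A $D$-valued cumulant with entries from both factors is zero.

Here $\kappa^D_\pi$ is computed from the inside out. The {\em value} of a block $\{i_1<\dots<i_m\}$ is
\begin{equation}\label{eq: value}
\kappa^D(a_{i_1}z_1,\dots,a_{i_{m-1}}z_{m-1},a_{i_m}),
\end{equation}
where $z_j$ is the product of the values of its children that lie between $i_j$ and $i_{j+1}$. Then $\kappa_\pi^D$ is the product of the values of the outer blocks.

Let $\rho_1,\rho_2$ be representations of $K_1,K_2$ in the two copies of $M_n(\C)$, not necessarily unitary. They define a homomorphism $\Theta:\C[K_1*K_2]\to\mathcal A$. In this section we omit $\Theta$ from the notation.

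\begin{lem}\label{lem: cumulants}
Suppose that $1/n\le\eta\le1$, and that $|\tau(k)|\le\eta$ and $|\varphi(k)|\le\eta$ for every letter $k$. Then the scalar cumulants of $\tau$ satisfy
\[|\kappa(k_1,\dots,k_r)|\le C^r\eta^{d(k_1,\dots,k_r)/2}.\]
\end{lem}

\begin{proof}
For letters of one colour this follows from M\"obius inversion, since a non-trivial product forces a non-trivial block in every partition. For mixed colours we express $\kappa$ through $\kappa^D$. Such comparisons of cumulants go back to \cite{NSS02}.

For $y=\alpha+\beta P\in D$ put $\chi(y)=\alpha$ and $\Delta(y)=\beta$. We first show that, for letters of one colour and $\|y_j\|\le1$,
\begin{equation}\label{eq: block}
v=\kappa^D(k_1y_1,\dots,k_{m-1}y_{m-1},k_m)\quad\text{satisfies}\quad\|v\|\le C^m,\quad|\Delta(v)|\le C^m\eta .
\end{equation}
If all $y_j\in\{1,P\}$, the product $k_1y_1\cdots k_m$ has the form $g_0Pg_1\cdots Pg_t$ with $g_i$ in the finite group. Define its {\em model moment} to be $P^t$ if all $g_i=e$, and $0$ otherwise. Extend this definition multilinearly in the $y_j$. We have $\varphi(g_0P\cdots Pg_t)=\prod_i\varphi(g_i)$, and $|\Tr(g_0P\cdots Pg_t)|\le1$ if $t\ge1$. So by \eqref{eq: expectation} the true and model moments differ by at most $C^m\eta$ when $\|y_j\|\le1$, and both are bounded by $C^m$. By M\"obius inversion the same bounds hold for their cumulants.

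The model cumulants are the scalars $\kappa^0(k_1,\dots,k_m)\prod_j\chi(y_j)$, where $\kappa^0$ denotes the cumulants of the indicator of $e$. Indeed, $\chi$ is multiplicative and $\chi(P)=0$. So with these cumulants a partition contributes only if no block spans an occurrence of $P$, and such partitions sum to the model moment. Since $\Delta$ vanishes on scalars, \eqref{eq: block} follows.

Define $T(y_1,\dots,y_f)\in D$ by requiring $\tau(y_0T(y_1,\dots,y_f))=\kappa(y_0,y_1,\dots,y_f)$ for all $y_0\in D$. For $f=0$ this gives $T=1$. The moment--cumulant formula for $\tau(y_0y_1\cdots y_f)$ becomes
\begin{equation}\label{eq: face}
y_1\cdots y_f=\sum_{\nu\in\NC(\{0,\dots,f\})}T\big((y_i)_{i\in V_0\setminus\{0\}}\big)\prod_{V\in\nu,\ V\ne V_0}\kappa((y_i)_{i\in V}),
\end{equation}
where $V_0$ is the block containing $0$.

Let $c_\pi$ be computed like $\tau(\kappa^D_\pi)$, with two changes. Each product $z_j$ in \eqref{eq: value} is replaced by $T$ of its factors. The trace of the product of the outer values is replaced by their scalar cumulant. We claim that
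\begin{equation}\label{eq: connected}
\kappa(k_1,\dots,k_r)=\sum_{\pi\in\NC(r)}c_\pi .
\end{equation}
In $\tau(\kappa^D_\pi)$, expand every $z_j$ by \eqref{eq: face}, with the index $0$ standing for the parent block. Expand the outer trace into scalar cumulants. In each resulting term, merge the blocks of $\pi$ that are grouped together in one of these expansions. This gives a non-crossing partition $\sigma\ge\pi$. Every $\sigma\ge\pi$ arises exactly once: this is the decomposition of the interval above $\pi$ into a product over the blocks of the Kreweras complement \cite[Lecture 9]{NS06}. Scalars pull out of $T$, $\kappa$ and $\kappa^D$, so the term equals $\prod_{S\in\sigma}c_{\pi|_S}$. Summing over $\pi$ shows that the right side of \eqref{eq: connected} satisfies \eqref{eq: moment}. This proves the claim.

A scalar cumulant with at least two entries vanishes if one of them is a scalar. The cumulant of $m$ copies of $P$ has modulus at most $16^m/n$. For $f\ge1$ the element $T(y_1,\dots,y_f)$ has trace zero, and its coefficient at $P$ in the basis $P,1-P$ is $n\kappa(P,y_1,\dots,y_f)$. Hence
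\[\|T(y_1,\dots,y_f)\|\le16^{f+1}\prod_i|\Delta(y_i)|\quad(f\ge1),\qquad
|\kappa(y_1,\dots,y_f)|\le16^f\prod_i|\Delta(y_i)|\quad(f\ge2).\]
So the value of every block, with at most one exception, enters $c_\pi$ only through $\Delta$. By \eqref{eq: block}, $|c_\pi|\le C^r\eta^{|\pi|-1}$.

Finally, $c_\pi=0$ unless every block has one colour. Removing interval blocks one at a time shows that at most $2(|\pi|-1)$ cyclically adjacent pairs of positions lie in different blocks. So $|\pi|-1\ge d(k_1,\dots,k_r)/2$ whenever $c_\pi\ne0$, and \eqref{eq: connected} gives the lemma.
\end{proof}

\section{Example of a discrete group without the Wiener property}\label{sec: nonwiener}

Let $p>3$ be a prime with $p\equiv3\pmod4$. Let $\Sigma$ be the group of non-zero squares in $\mathbb F_p$, and put $n=|\Sigma|=(p-1)/2$ and $\psi(x)=e^{2\pi ix/p}$. The operators
\[(k_{b,h}f)(x)=\psi(bx)f(hx),\qquad b\in\mathbb F_p,\ h\in\Sigma,\]
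form a two-generated group $K$ of unitaries on $\ell^2(\Sigma)$, of odd order $pn$. Denote this representation of $K$ by $\rho$. The operators $k_{b,1}$ span the diagonal matrices, and the operators $k_{0,h}$ permute the basis transitively. So $\rho(\C[K])=M_n(\C)$.

Let $P$ be the orthogonal projection onto the vector $\xi(x)=n^{-1/2}\psi(x^2)$.

\begin{lem}\label{lem: weil}
For $k\in K\setminus\{e\}$ we have $|\frac1n\Tr\rho(k)|\le Cp^{-1/2}$ and $|\Tr(P\rho(k))|\le Cp^{-1/2}$.
\end{lem}

\begin{proof}
The trace of $k_{b,h}$ is zero if $h\ne1$, and is $\frac12\sum_{y\ne0}\psi(by^2)$ if $h=1$. Also
\[\Tr(Pk_{b,h})=\frac1{2n}\sum_{y\ne0}\psi\big(by^2+(h^2-1)y^4\big).\]
Since $-1\notin\Sigma$, this polynomial is non-constant unless $(b,h)=(0,1)$. Now apply Weil's bound \cite{We48}: $|\sum_{y\in\mathbb F_p}\psi(q(y))|\le(\deg q-1)\sqrt p$ when $0<\deg q<p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: pair}]
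Let $R\ge1$ be the constant of Lemma \ref{lem: cumulants}. Let $\varepsilon$ be given by Lemma \ref{lem: criterion}, and put $\eta=\varepsilon^2$. Choose $p$ so large that $1/n$ and the bounds in Lemma \ref{lem: weil} are less than $\eta$.

Take a non-zero matrix $Z$ with $Z=PZ(1-P)$, and put $S=1+Z$. Then $S^{-1}PS=P+Z$ is not self-adjoint. The two shares are the representations
\[\rho_1=\rho,\qquad\rho_2=S\rho(\cdot)S^{-1}\]
of two copies $K_1,K_2$ of $K$. If $Z$ is small enough, they satisfy the assumptions of Lemma \ref{lem: cumulants}. Let $G=K_1*K_2$, and let $\Theta:\C[G]\to\mathcal A$ be as in Section \ref{sec: amalgam}. By Lemmata \ref{lem: cumulants} and \ref{lem: criterion}, the function $\tau\circ\Theta$ is bounded on $G$. It defines a continuous functional on $\ell^1(G)$ that vanishes on $\ker\Theta$ and equals $1$ at the identity. So the closure $\mathcal I$ of $\ker\Theta$ is a proper ideal of $\ell^1(G)$.

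Each intersection $\mathcal I\cap\C[K_j]$ is the self-adjoint maximal ideal $\ker\rho$, so neither share reveals $Z$. Now we combine them. Choose $a=a^*\in\C[K_1]$ with $\rho(a)=P$, and $b\in\C[K_2]$ with $\rho(b)=P+Z$. Then $\Theta(a)=P=\Theta(b)$. Hence $a-b\in\mathcal I$ and $a-b^*\in\mathcal I^*$, so $b-b^*\in\mathcal I+\mathcal I^*$. But $\rho(b-b^*)=Z-Z^*\ne0$. Thus the ideal $(\mathcal I+\mathcal I^*)\cap\C[K_2]$ strictly contains $\ker\rho$, and so it contains $1$.

A unitary representation that annihilates $\mathcal I$ also annihilates $\mathcal I^*$, and is therefore zero.
\end{proof}

\section{Example of a non-amenable group with the Wiener property}\label{sec: wiener}

Here we finish the proof of Theorem \ref{thm: main}. The trivial representation annihilates the augmentation ideal, so the next lemma is enough. For abstract group rings, simple augmentation ideals were found in \cite{BHPS76}. Our argument is a F\o lner version of the usual one for topologically free actions \cite{AS94}.

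\begin{lem}
Let $G=\SL_\infty(\Q)$. The only non-zero proper closed ideal of $\ell^1(G)$ is the augmentation ideal.
\end{lem}

\begin{proof}
Let $\mathcal I$ be such an ideal, and choose $a\in\mathcal I$ with $a(e)=1$. Choose $m\ge2$ and a finite set $S\subset\SL_m(\Q)\setminus\{e\}$ such that $\sum_{g\notin S\cup\{e\}}|a(g)|<1/2$. Let $U\cong\Q^m$ be the subgroup of $\SL_{m+1}(\Q)$ whose elements differ from the identity only in the last column. The group $\SL_m(\Q)$ normalizes $U$ and acts on it in the standard way. The characters of the closed subalgebra of $\ell^1(G)/\mathcal I$ generated by $U$ form a non-empty $\SL_m(\Q)$-invariant set $\Lambda\subset\widehat U$.

Suppose that $\Lambda$ contains a non-trivial character $\chi$. Then $W=\{v:\chi(\Q v)=\{1\}\}$ is a proper subspace of $\Q^m$. For each $x\in S$ choose a non-zero vector in $(x-1)\Q^m$. Some hyperplane avoids all these vectors. After moving $\chi$ by an element of $\SL_m(\Q)$, we may assume that this hyperplane contains $W$. Then no $x\in S$ fixes $\chi$.

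Let $(F_i)$ be a F\o lner sequence in $U$, and put
\[\lambda_i=\frac1{|F_i|}\sum_{f\in F_i}\overline{\chi(f)}\,f .\]
Then $\|\lambda_i\|_1=1$, and $\|u\lambda_i-\chi(u)\lambda_i\|_1\to0$ for every $u\in U$. Given $x\in S$, choose $u$ with $\chi(u)\ne\chi(x^{-1}ux)$. The identity $(\lambda_iu)x\lambda_i=\lambda_ix\big((x^{-1}ux)\lambda_i\big)$ shows that $\|\lambda_ix\lambda_i\|_1\to0$. So $\|\lambda_ia\lambda_i-\lambda_i^2\|_1<1$ for large $i$, and $\lambda_i^2$ has norm less than $1$ modulo $\mathcal I$. This contradicts $\chi(\lambda_i^2)=1$.

Hence $\Lambda$ consists of the trivial character. In $\ell^1(G)/\mathcal I$, every $u\in U$ then has spectrum $\{1\}$, and its positive and negative powers are bounded. By Gelfand's theorem \cite{Ge41}, such an element equals $1$. So the normal subgroup $\{g:1-g\in\mathcal I\}$ contains $U$. Since $G$ is simple, this subgroup is $G$, and $\mathcal I$ is the augmentation ideal.
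\end{proof}

\end{document}
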